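\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Stable log-log blow-up for the $L^2$-critical Hartree equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Hartree equation, $L^2$-critical, blow-up dynamics, log-log law}
\subjclass[2020]{Primary 35Q55; Secondary 35B35, 35B40, 35B44}

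\begin{abstract}
We study the $L^2$-critical Hartree equation $iu_t+\Delta u+(|x|^{-2}*|u|^2)u=0$ in $\R^4$. We find an open set of $H^1$ initial data, accumulating at the ground state, whose solutions blow up in finite time at the log-log rate and concentrate exactly the mass of the ground state. No symmetry is assumed and no numerical computation is used. The spectral property on which the Merle--Rapha\"el theory rests is false for this equation, because the potential has a long range. We replace it by a local virial estimate with an exponential weight and a Liouville theorem for the linearized operator.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
The subject of this paper is the Hartree equation
\begin{equation}\label{CP}
\begin{cases}
iu_t+\Delta u+V[|u|^2]u=0,\quad (t,x)\in\R\times\R^4,\\
u|_{t=0}=u_0\in H^1(\R^4),
\end{cases}
\qquad V[\rho]:=|x|^{-2}*\rho .
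\end{equation}
Since $-\Delta V[\rho]=4\pi^2\rho$, this is the attractive Schr\"odinger--Poisson system in its critical dimension. The problem is locally well-posed in $H^1$, and $\|\nabla u(t)\|_{L^2}\to\infty$ at the maximal time $T$ if $T$ is finite \cite{Caz}. Three quantities are conserved:
\begin{itemize}
\item Mass: $M(u)=\int|u|^2$.
\item Energy: $E(u)=\frac12\int|\nabla u|^2-\frac14\int V[|u|^2]|u|^2$.
\item Momentum: $P(u)=\Im\int\bar u\nabla u$.
\end{itemize}
The equation is invariant under translations, phase rotations, Galilean transforms, and the scaling $u\mapsto\lambda^2u(\lambda^2t,\lambda x)$, which preserves the mass.

The \emph{ground state} $Q$ is the unique positive radial $H^1$ solution of
\[
\Delta Q-Q+V_QQ=0,\qquad V_Q:=V[Q^2].
\]
It has zero energy and optimizes the inequality
\begin{equation}\label{GN}
\int V[|u|^2]|u|^2\le\frac{2}{M_Q}\|u\|_{L^2}^2\|\nabla u\|_{L^2}^2,\qquad M_Q:=M(Q);
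\end{equation}
see \cite{KLR,MXZ}. Hence blow-up requires $M(u_0)\ge M_Q$.

\subsection{On the log-log regime for local nonlinearities}
For the equation $iu_t+\Delta u+|u|^{4/d}u=0$, the blow-up rate
\[
\|\nabla u(t)\|_{L^2}\sim\sqrt{\frac{\log|\log(T-t)|}{T-t}}
\]
was predicted in \cite{Fr,LPSS} and first obtained by Perelman \cite{Per} for $d=1$. Merle and Rapha\"el \cite{MR1,MR2,MR3,MR4,MR5} proved that it holds on an open subset of $H^1$. Their main tool is a local virial estimate. It requires the \emph{spectral property}: the quadratic form arising from the virial identity must be coercive on a subspace of finite codimension. This property is proved in \cite{MR1} for $d=1$ and checked numerically in \cite{FMR,YRZ1} for $d\le10$. For a log-log bound without restriction on the mass, see Kwak and Kwon \cite{KK}.

Lan \cite{Lan} carried the local virial argument over to fractional dispersion of order close to $2$. He used a profile given by a Taylor polynomial, obtained the spectral property by perturbation, and proved an upper bound on the rate with a logarithmic loss. For the half-wave equation, a log-log upper bound is due to Kim, Kwon and Park \cite{KKP}.

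\subsection{Blow-up results for the $L^2$-critical Hartree equation}
Data with negative energy and finite variance blow up, by the variance identity, but this gives no rate. The solutions whose dynamics have been described are of other types.

\smallskip\noindent{\bf(1) Minimal mass solutions.} The pseudo-conformal transform of $e^{it}Q$ blows up at the rate $(T-t)^{-1}$. Minimal mass blow-up solutions are classified in \cite{MXZ,MMZ}.

\smallskip\noindent{\bf(2) Perturbations and multi-bubbles.} Krieger, Lenzmann and Rapha\"el \cite{KLR} proved a finite codimensional stability result for pseudo-conformal blow-up. Solutions with several bubbles are constructed in \cite{GSW,SW}.

\smallskip
Simulations and formal asymptotics of Yang, Roudenko and Zhao \cite{YRZ2} indicate that stable blow-up for \eqref{CP} follows the log-log law. To our knowledge, even the existence of one such solution has been open.

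There is a structural obstruction. Let $m(r)=\int_{|y|\le r}Q^2$, so that $V_Q'=-2m/r^3$. On imaginary perturbations $if$, the virial quadratic form is
\[
\int|\nabla f|^2-\int\frac{m(|y|)}{|y|^2}f^2 .
\]
Hardy's inequality in $\R^4$ has sharp constant $1$, and it gives $2\|\nabla Q\|_{L^2}^2=\int V_QQ^2\le M_Q\|\nabla Q\|_{L^2}^2$. Thus $m(\infty)=M_Q\ge2>1$, and the form takes negative values on functions supported in infinitely many disjoint annuli. So \emph{the spectral property is false} for \eqref{CP}, whatever finite set of orthogonality conditions is imposed. For the same reason, $-\Delta-V_Q$ has infinitely many bound states.

\subsection{Main results}
In the following statement, $Q_b=Qe^{-ib|x|^2/4}+O(b^2)$ is the profile of Proposition \ref{P:prof}.

\begin{theorem}[Stable log-log blow-up]\label{MT}
There is an open set $\mathcal O\subset H^1(\R^4)$ which contains the ball of center $Q_b$ and radius $b^7$ for every small $b>0$, and has the following property. If $u_0\in\mathcal O$, the solution of \eqref{CP} blows up at a finite time $T>0$, and:
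\begin{enumerate}
\item Blow-up rate:
\begin{equation}\label{rate}
\lim_{t\to T}\frac{\|\nabla u(t)\|_{L^2}}{\|\nabla Q\|_{L^2}}\sqrt{\frac{T-t}{\log|\log(T-t)|}}=\frac1{\sqrt{2\pi}}.
\end{equation}
\item Blow-up profile: there are $u^*\in L^2$ and parameters $\lambda(t),x(t),\gamma(t)$ such that, as $t\to T$, $x(t)$ converges, $\lambda(t)\|\nabla u(t)\|_{L^2}\to\|\nabla Q\|_{L^2}$, and
\begin{equation}\label{prof}
u(t)-\frac{e^{i\gamma(t)}}{\lambda(t)^2}Q\Big(\frac{\cdot-x(t)}{\lambda(t)}\Big)\to u^*\quad\text{in }L^2 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
The set $\mathcal O$ has $Q$ in its closure. Since $E(Q_b)=O(b^8)$, it contains data of negative, zero and positive energy. We do not prove that it contains every datum of negative energy and slightly supercritical mass. That question remains open.
\end{remark}

\begin{remark}
From \cite{Lan} we take the plan of combining a profile of polynomial accuracy with the first order virial identity, and of summing over successive time intervals. There the error of the profile limits the bound on the rate. Here the exponential scale $e^{-\pi/b}$ comes from the weight in the virial identity, and an error $O(b^8)$ is enough for the exact law.
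\end{remark}

\begin{remark}
Other ideas are borrowed as follows. A Lyapunov functional made of a local virial and a local mass appears in \cite{MR4}, and the derivation of \eqref{prof} follows \cite{MR5}. Exponential weights in commutator estimates go back to \cite{Ag,FH}, and we complete the square as in \cite{KMM}. The reduction to a linear Liouville theorem by compactness is in the spirit of \cite{MM}. For local nonlinearities, embedded eigenvalues are excluded in \cite{Kim}; we do not use that result.
\end{remark}

\subsection{Outline of the proof}

\subsubsection{Profile and modulation}
We write the rescaled solution as $Q_b+\e$. In the rescaled time $s$, we have $\lambda_s/\lambda\approx-b$. The aim is to keep $\e$ of size $b^3$ for all $s$, and to prove $b\log s\to\pi$.

\subsubsection{The local virial estimate}
Freeze $b$ at a value $\beta$. In self-similar variables, a wave of frequency $\kappa^2$ is separated from infinity by a barrier of width $2\kappa/\beta$. We use a virial weight that grows across this barrier at the Agmon rate. For each $\mu>\kappa^2$, this gives a functional $\cS$ with
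\[
\cS_s\le C\Gamma-c\,\N,\qquad\Gamma\approx e^{-\pi\kappa^2/\beta},
\]
where $\N/\Gamma$ controls the solution with a weight close to $e^{\kappa|y|}$. No spectral information is needed at this stage.

\subsubsection{Damping of the error}
For $\mu=1$, the functional $\cS$ controls $\e$ and $b-\beta$ during an exponentially long time. On average over this time, the solution decays like $e^{-\kappa|y|}$, with $\kappa$ close to $1$. Apart from the modes due to symmetries, no mode of the linearized equation decays that fast (Proposition \ref{P:Liou}). Hence $\e$ becomes smaller than it was initially, and the argument can be restarted.

\subsubsection{Proof of Theorem \ref{MT}}
For $\mu\ne1$, the variation of $\cS$ is essentially $(\mu-1)\beta$ times that of $b$. Taking $\kappa^2<\mu<1$ bounds the speed of decrease of $b$ from above. Taking $\mu>\kappa^2>1$ bounds it from below, because $e^{\kappa|y|}Q\notin L^2$. Letting $\kappa\to1$ yields \eqref{rate}.

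\subsection{Notations}
We write $(f,g)=\Re\int f\bar g$, $\|f\|=\|f\|_{L^2}$, $r=|y|$ and $\Lambda=2+y\cdot\nabla$. The angular part of the gradient is $\nabla_\perp$, and $\mathcal V(w)=\Im\int\bar w\,y\cdot\nabla w$. For $b>0$ we set
\[
\|w\|_b^2=\int|\nabla w|^2+\int\frac{|w|^2}{1+br}.
\]
Hardy's inequality gives
\begin{equation}\label{Hardy}
\|V[fg]\|_{L^\infty}\le\|\nabla f\|\|\nabla g\|,\qquad\int V[|f|^2]|g|^2\le\|f\|^2\|\nabla g\|^2 .
\end{equation}
Let $\mathcal Y$ be the space of smooth functions all of whose derivatives are $O(e^{-\theta r})$ for every $\theta<1$. The linearized operator is $\cL(g+if)=L_+g+iL_-f$, where
\[
L_-=-\Delta+1-V_Q,\qquad L_+g=L_-g-2QV[Qg].
\]
Finally, $\mathcal Q(w)=\|w\|_{H^1}^2-(\cL w,w)$ is the potential part of its quadratic form.

\section{Construction of the nonlinear blow-up profile}

We use the following known facts. The ground state is decreasing, belongs to $\mathcal Y$, and satisfies $Q\ge cr^{-3/2}e^{-r}$ for $r\ge1$. The operator $L_-$ is nonnegative with kernel $\R Q$. By \cite{KLR}, $\ker L_+=\operatorname{span}\{\partial_jQ\}$. Direct computation gives
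\begin{equation}\label{alg}
L_+\Lambda Q=-2Q,\qquad L_-(y_jQ)=-2\partial_jQ,\qquad L_-(r^2Q)=-4\Lambda Q .
\end{equation}

In particular $L_+$ is invertible on radial functions. Its inverse preserves the radial elements of $\mathcal Y$: if $L_+g=F$, then $L_-g=F+2QV[Qg]$, and the usual decay estimates apply. Put
\[
T_1=L_+^{-1}(\tfrac14r^2Q),\qquad c_0=\tfrac14\|yQ\|^2,\qquad \Z=\{Q,\ r^2Q,\ y_jQ,\ iT_1\}.
\]
By \eqref{alg}, $2(T_1,Q)=c_0$.

\begin{lemma}[Coercivity]\label{L:coer}
There is $\omega_0\in(0,1)$ such that $(\cL w,w)\ge\omega_0\|w\|_{H^1}^2$ for all $w\in H^1$ orthogonal to $\Z$.
\end{lemma}

\begin{proof}
We follow \cite{We}. By \eqref{GN}, $L_+\ge0$ on $Q^\perp$. If $g\perp Q$ and $(L_+g,g)=0$, then $L_+g\in\R Q$, so $g\in\operatorname{span}\{\Lambda Q,\partial_jQ\}$. The conditions $g\perp r^2Q,y_jQ$ then force $g=0$. Likewise $L_->0$ on $T_1^\perp$. Since $\mathcal Q$ is weakly continuous on $H^1$, positivity implies coercivity.
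\end{proof}

\begin{proposition}[Approximate profile]\label{P:prof}
There is a smooth family $b\mapsto Q_b\in\mathcal Y$ of radial functions with $Q_0=Q$ and $\partial_bQ_b|_{b=0}=-\frac i4r^2Q$, such that for small $b$:
\begin{enumerate}
\item Equation: $\Psi_b:=\Delta Q_b-Q_b+V[|Q_b|^2]Q_b+ib\Lambda Q_b=O(b^8)$ in $\mathcal Y$.
\item Energy and mass: $E(Q_b)=O(b^8)$ and $M(Q_b)\ge M_Q$.
\item The function $J_\mu(b)=\beta\,\mathcal V(Q_b)+\mu M(Q_b)$ satisfies, for small $\beta>0$ and $|b-\beta|\le2\beta^2$,
\begin{equation}\label{J}
J_\mu'(b)=2c_0\beta\big(\mu-1+O(\beta)\big),\qquad
J_1'(b)=\big(2c_0+O(\beta^2)\big)(b-\beta)+O(\beta^7).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Set $Q_b=e^{-ibr^2/4}R$ with $R=Q+b^2T_1+b^4T_2+b^6T_3$ real. Then
\[
e^{ibr^2/4}\Psi_b=\Delta R-R+\tfrac14b^2r^2R+V[R^2]R .
\]
The coefficient of $b^{2j}$ is $-L_+T_j$ plus a radial element of $\mathcal Y$ determined by $Q$ and the previous $T_i$. Solving for $j=1,2,3$ proves (1).

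Scaling gives $(\Psi_b,\Lambda Q_b)=-2E(Q_b)$. So $E(Q_b)=O(b^8)$ and $\partial_bE(Q_b)=O(b^7)$. Next, $M(Q_b)=M_Q+c_0b^2+O(b^4)$ and $\mathcal V(Q_b)=-2c_0b+O(b^3)$, and these polynomial expansions can be differentiated. This proves (2) and the first formula in \eqref{J}. The gradient of $2E+M+b\mathcal V$ at $Q_b$ is $-2\Psi_b$. Therefore $\partial_bM(Q_b)+b\,\partial_b\mathcal V(Q_b)=O(b^7)$, which gives the second formula.
\end{proof}

\section{Modulation theory}

A Galilean transform reduces Theorem \ref{MT} to the case of zero momentum. From now on,
\begin{equation}\label{stand}
P(u_0)=0,\qquad M(u_0)<M_Q+\alpha_0,\qquad E_0:=E(u_0),
\end{equation}
where $\alpha_0>0$ is a small constant fixed in Section \ref{S:proof}.

\subsection{Geometrical decomposition}

\begin{proposition}\label{P:dec}
While $u(t)$ is close to $Q$ in $H^1$ up to scaling, translation and phase, there are $C^1$ parameters $\lambda,x,\gamma,b$ such that
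\begin{equation}\label{dec}
u(t,x)=\frac{e^{i\gamma(t)}}{\lambda(t)^2}\big(Q_{b(t)}+\e(t)\big)\Big(\frac{x-x(t)}{\lambda(t)}\Big),
\end{equation}
where $|b|+\|\e\|_{H^1}$ is small and
\begin{equation}\label{orth}
(\e,i\Lambda Q_b)=(\e,r^2Q)=(\e,y_jQ)=(\e,iT_1)=0 .
\end{equation}
The parameters are locally unique and are locally Lipschitz functions of $u(t)$.
\end{proposition}

\begin{proof}
Pair the directions $-\frac i4r^2Q$, $\Lambda Q$, $\partial_jQ$, $iQ$ with $i\Lambda Q$, $r^2Q$, $y_jQ$, $iT_1$. The resulting matrix is triangular, with diagonal entries $c_0$, $-4c_0$, $-M_Q/2$, $c_0/2$. The implicit function theorem applies.
\end{proof}

Conservation of mass and $M(Q_b)\ge M_Q$ give
\begin{equation}\label{mass}
\|\e\|^2\le\alpha_0+C\|\nabla\e\| .
\end{equation}

\subsection{Modulation estimates}
Define $s$ by $ds=dt/\lambda^2$. For $b>0$, put
\begin{gather*}
\D=\|\e\|_b^2+\lambda^2|E_0|,\qquad
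\Xi=b\|\nabla\e\|+\D+b^8+\Big|\Im\int\bar\e\nabla\e\Big|,\\
\Mod=\Big|\frac{\lambda_s}\lambda+b\Big|+\Big|\frac{x_s}\lambda\Big|+|\gamma_s-1|+|b_s| .
\end{gather*}

\begin{proposition}\label{P:mod}
With $U=V[|Q_b+\e|^2]$, the following hold.
\begin{enumerate}
\item Equation of $\e$:
\begin{align}
\e_s={}&i\Delta\e-i\gamma_s\e+iU\e+\frac{\lambda_s}\lambda\Lambda\e+\frac{x_s}\lambda\cdot\nabla\e+i\big(U-V[|Q_b|^2]\big)Q_b\label{eqe}\\
&+i\Psi_b-b_s\partial_bQ_b+\Big(\frac{\lambda_s}\lambda+b\Big)\Lambda Q_b+\frac{x_s}\lambda\cdot\nabla Q_b-i(\gamma_s-1)Q_b .\nonumber
\end{align}
\item Conservation of energy:
\begin{equation}\label{energy}
2(\e,Q_b)+2\lambda^2E_0=\|\nabla\e\|^2-\mathcal Q(\e)+O\big((b+\|\e\|_{H^1})\|\nabla\e\|^2+b^8\big).
\end{equation}
\item Control of the parameters:
\begin{equation}\label{mod}
\Mod\le C\,\Xi\le C(\D^{1/2}+b^8),\qquad |(\e,Q)|\le C(b\|\nabla\e\|+\D+b^8).
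\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Inserting \eqref{dec} in \eqref{CP} gives (1). For (2), expand $\lambda^2E_0=E(Q_b+\e)$. The linear term is $(-Q_b+ib\Lambda Q_b-\Psi_b,\e)$, and $(i\Lambda Q_b,\e)=0$. The other terms are estimated by \eqref{Hardy}. The bound on $(\e,Q)$ follows from (2).

Expanding $P(Q_b+\e)=0$ gives $|(\e,i\nabla Q)|\le C\Xi$. Also $|(\e,i\Lambda Q)|\le Cb\|\nabla\e\|$ by \eqref{orth}. Now differentiate \eqref{orth} and use \eqref{eqe}. The modulation terms appear through a small perturbation of the matrix in Proposition \ref{P:dec}. Up to $O(\Xi)$, the remaining terms are $(\e,\cL(i\phi))$ with $\phi=i\Lambda Q,\ r^2Q,\ y_jQ,\ iT_1$. By \eqref{alg}, these are multiples of $(\e,Q)$, $(\e,i\Lambda Q)$, $(\e,i\partial_jQ)$ and $(\e,r^2Q)$. All of them are $O(\Xi)$.
\end{proof}

\section{The local virial argument}\label{S:vir}

In this section we fix $\kappa>0$, $\mu>\kappa^2$, and then a small $\eta>0$. Constants may depend on these numbers, but not on the small parameter $\beta>0$. We write $\xi=\beta r$.

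\subsection{The weights}
Let $C_1=2\sup e^{r/2}Q$. Choose $C_0$ so that $|p|\le C_1e^{-r/2}$ implies $2V[|p|^2]\le C_0\langle r\rangle^{-2}$, and put $K=16C_0$. We need three smooth functions of $\xi$.

\smallskip\noindent{\bf(a)} Take $\phi$ smooth, with $0\le\phi'\le1$, $\phi=0$ on $[0,\eta]$, $\phi$ constant near $\kappa$, and $\phi(t)\ge t-3\eta$ on $[0,\kappa]$. Let $k_0(\xi)=\phi(\sqrt{\kappa^2-\xi^2/4})$ for $\xi\le2\kappa$, and $k_0=0$ afterwards. Then
\begin{equation}\label{k0}
k_0\dot k_0\ge-\Big(1-\frac\eta\kappa\Big)\frac\xi4,\qquad \Big|2\int_0^\infty k_0-\pi\kappa^2\Big|\le12\kappa\eta,
\end{equation}
where the dot denotes $d/d\xi$. Put $\kappa'=k_0(0)\in[\kappa-3\eta,\kappa)$.

\smallskip\noindent{\bf(b)} Take $\psi_1>0$ on $(0,\infty)$, equal to $\xi^{-2K}$ near $0$ and to $\sqrt{\xi^2-4\kappa^2}$ for $\xi\ge2\kappa+\eta$, with $\dot\psi_1>0$ on $[\kappa,\infty)$.

\smallskip\noindent{\bf(c)} Take $h$ with $h=0$ on $[0,2\kappa+\eta]$, $0\le h<\xi$ for $\xi>0$, $h=\xi-\eta\xi^{-2}$ for large $\xi$, and
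\[
\int_0^\infty(\xi-h)\,d\xi=\mu+\kappa^2 .
\]
This is possible because $\mu+\kappa^2>(2\kappa+\eta)^2/2$ for small $\eta$.

\smallskip
Let $\xi_*>0$ be such that $k_0=\kappa'$ and $\psi_1=\xi^{-2K}$ on $(0,\xi_*]$. For a large constant $R_0$, choose a smooth odd function $\psi_*$, convex on $[0,\infty)$, with $\psi_*'>0$ and $\psi_*=r^{-2K}e^{2\kappa'r}$ for $r\ge R_0$. Define
\begin{gather*}
\Gamma=\beta^{-2K}\exp\Big(-\frac2\beta\int_0^\infty k_0\Big),\qquad
\psi(r)=\begin{cases}\Gamma\psi_*(r),&\xi\le\xi_*,\\ \psi_1(\xi)\exp\big(-\frac2\beta\int_\xi^\infty k_0\big),&\xi\ge\xi_*,\end{cases}\\
\chi(r)=\frac\xi2\psi(r)-\int_0^\xi h .
\end{gather*}
For small $\beta$, the function $\psi$ is smooth with $\psi'>0$. Both $\psi$ and $\chi$ are $O(e^{-c/\beta})$ for $\xi\le\kappa$, and
\begin{equation}\label{Gam}
|\beta\log\Gamma+\pi\kappa^2|\le13\kappa\eta .
\end{equation}
Moreover,
\begin{equation}\label{wts}
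|\xi-\psi|+|\mu-\chi|\le\frac C{1+\xi},\qquad \mu-\chi-\frac{(\xi-\psi)^2}4\ge\frac c{1+\xi}.
\end{equation}
Indeed, $\mu-\chi-\frac14(\xi-\psi)^2=\mu+\int_0^\xi h-\frac14(\xi^2+\psi^2)$. This is decreasing for $\xi\le2\kappa+\eta$, and equals $\int_\xi^\infty(\xi'-h)\,d\xi'$ afterwards.

We now define
\[
\F(w)=\int(\xi-\psi)\,\Im(\bar w\partial_rw)+(\mu-\chi)|w|^2,\qquad \cS(w)=2E(w)+\F(w).
\]
By \eqref{wts},
\begin{equation}\label{Fcoer}
|\F(w)|\le C\|w\|_\beta^2,\qquad \|\nabla w\|^2+\F(w)\ge c\|w\|_\beta^2,
\end{equation}
and both inequalities hold pointwise for the integrands.

\subsection{The virial estimate in self-similar variables}
For a large constant $\xi^*$, put
\[
\N(v)=\int\psi'\Big(\frac{|v|^2}{\langle r\rangle^2}+\beta^2|\nabla v|^2+\frac{\beta^2|v|^2}{1+\xi}\Big)+\beta\int_{\xi\ge\xi^*}|\nabla v|^2 .
\]

\begin{proposition}[Local virial estimate]\label{P:vir}
Let $\beta$ be small, and let $v$ be an $H^1$ solution of
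\begin{equation}\label{ss}
iv_\tau+\Delta v+V[|v|^2]v+i\beta\Lambda v=0 .
\end{equation}
Suppose that at each time $v=p+e$, with $|p|\le C_1e^{-r/2}$, $\|\nabla e\|\le\beta^2$ and $\|e\|\le\frac1{10}$. Then
\[
\frac d{d\tau}\cS(v)+c\,\N(v)\le C\Gamma .
\]
\end{proposition}

\begin{proof}
\step{Step 1: The identity.}
Let $X=\psi(r)y/r$. Along \eqref{ss}, the mass is conserved, $\frac d{d\tau}E=-2\beta E$, and $\frac d{d\tau}\mathcal V=4E$. The local conservation laws for mass and momentum therefore give
\[
\frac d{d\tau}\cS=-\mathcal B+\mathcal G,\qquad
\mathcal G=\iint\frac{(X(y)-X(z))\cdot(y-z)}{|y-z|^4}|v(y)|^2|v(z)|^2,
\]
where
\begin{align*}
\mathcal B=\int{}&2\psi'|\partial_rv|^2+\frac{2\psi}r|\nabla_\perp v|^2-\frac12(\Delta\operatorname{div}X)|v|^2\\
&+\big(\beta(r\psi'-\psi)+2\chi'\big)\Im(\bar v\partial_rv)+\xi\chi'|v|^2 .
\end{align*}
The quantities $\cS,\mathcal B,\mathcal G$ are continuous on $H^1$. So the identity extends from smooth, rapidly decaying solutions to $H^1$ solutions.

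\step{Step 2: A sum of squares.}
Let $\Theta'=\frac\xi2-\frac{\beta h}{2\psi'}$. The coefficient of $\Im(\bar v\partial_rv)$ is $4\psi'\Theta'$. On the support of $h$ we have $\psi\psi'=\beta\xi$, and hence, everywhere,
\[
\xi\chi'-2\psi'\Theta'^2=\frac{\beta\psi}{2\xi}(\xi^2-h^2).
\]
Also $\Delta\operatorname{div}X=\psi'''+\frac6r\psi''+\frac3{r^2}(\psi'-\frac\psi r)$. Put $\mathcal Av=r^{-3/2}\partial_r(r^{3/2}\sqrt{\psi'}\,e^{i\Theta}v)$. Integration by parts gives
\begin{gather}
\mathcal B=\int2|\mathcal Av|^2+\frac{2\psi}r|\nabla_\perp v|^2+\cW|v|^2,\label{sq}\\
\cW=\frac12\psi'(\log\psi')''+\frac{3\psi}{2r^3}+\frac{\beta\psi}{2\xi}(\xi^2-h^2).\nonumber
\end{gather}
With $k=\psi'/(2\psi)$, the first term of $\cW$ equals $\psi(2kk'+k''-k'^2/k)$. We claim that
\begin{equation}\label{W}
\cW\ge\begin{cases}c\Gamma r^{-2}-C\Gamma,&r\le R_0,\\ \frac K{2r^2}\psi',&R_0\le r\le\xi_*/\beta,\\ c\beta\psi\,\xi^{-2},&\xi\ge\xi_*.\end{cases}
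\end{equation}
The first case is clear. In the second, $k=\kappa'-K/r$, and it suffices to take $R_0$ large.

In the third case, $k=k_0+\beta\dot\psi_1/(2\psi_1)$. On a compact range of $\xi$, we have $k\ge c(k_0+\beta)$. Since $k_0$ is smooth and nonnegative, $\dot k_0^2\le Ck_0$. Therefore
\[
k''-k'^2/k=O(\beta^2),\qquad 2kk'=2\beta k_0\dot k_0+O(\beta^2).
\]
The supports of $k_0$ and $h$ are disjoint, so \eqref{k0} gives $\cW\ge c\beta\psi$ there. For large $\xi$, we have $2kk'+k''-k'^2/k=O(\beta^3\xi^{-3})$ and $\xi^2-h^2\ge\eta/\xi$. This proves \eqref{W}.

The same bounds show that $|\Theta'|+|\psi''/\psi'|\le C/(1+\xi)$. Hence
\begin{equation}\label{grad}
\psi'|\partial_rv|^2\le2|\mathcal Av|^2+C\psi'\big(r^{-2}+(1+\xi)^{-2}\big)|v|^2 .
\end{equation}
Choose $\xi^*$ so large that, for $\xi\ge\xi^*$, the last term is at most $\frac14\cW|v|^2$. In that region $\psi'\ge\beta$ and $2\psi/r\ge\beta$. Elsewhere we multiply \eqref{grad} by $c\beta^2$ and use $\psi/r\ge c\beta\psi'$. We obtain
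\begin{equation}\label{Blow}
\mathcal B\ge c\,\N+\frac\beta2\int_{\xi\ge\xi^*}|\nabla v|^2+\frac12\int_{r\ge R_0}\cW|v|^2-C\Gamma .
\end{equation}

\step{Step 3: The nonlinear term.}
Let $\Pi(y)=\sup_{|z|\le|y|}|X(y)-X(z)|/|y-z|$. By symmetry,
\[
\mathcal G\le2\int\Pi\,V[|v|^2]|v|^2\le2\int\Pi\,\big(C_0\langle r\rangle^{-2}+2V[|e|^2]\big)|v|^2 .
\]
By convexity, $\Pi\le\psi'$ for $\xi\le\xi_*$. For $\xi_*\le\xi\le2\xi^*$, we have $\Pi\le C\psi$. Finally, $X-\beta y$ is bounded, and its gradient is $O(\beta\xi^{-2})$ for large $\xi$. So, after increasing $\xi^*$, $\Pi\le2\beta$ for $\xi\ge\xi^*$.

By \eqref{W} and the choice of $K$, the term containing $C_0$ is at most $C\Gamma+\frac14\int_{r\ge R_0}\cW|v|^2$. For $\xi\le2\xi^*$, we use $V[|e|^2]\le\beta^4$, which gives a contribution $C\Gamma+o(1)\int_{r\ge R_0}\cW|v|^2$ as $\beta\to0$. For the remaining region, let $\theta$ be a cut-off equal to $0$ for $\xi\le\xi^*$ and to $1$ for $\xi\ge2\xi^*$. By \eqref{Hardy},
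\[
8\beta\int V[|e|^2]|\theta v|^2\le16\beta\|e\|^2\int_{\xi\ge\xi^*}|\nabla v|^2+C\beta^3\int_{\xi^*\le\xi\le2\xi^*}|v|^2 .
\]
All these terms are absorbed by \eqref{Blow}.
\end{proof}

\subsection{The virial estimate in the $\e$ variable}
Let $I=[s_1,s_2]$ be an interval on which \eqref{dec} holds and
\begin{equation}\label{I}
\Big|\frac1b-\frac1\beta\Big|\le1,\qquad\overline\D:=\sup_I\D\le\beta^5 .
\end{equation}
With $t_2=t(s_2)$, we attach to $I$ the exactly self-similar variables
\[
\tilde\lambda^2=\lambda(t_2)^2+2\beta(t_2-t),\qquad d\tau=\frac{dt}{\tilde\lambda^2},\qquad v(\tau,y)=\tilde\lambda^2u(t,x(t_2)+\tilde\lambda y).
\]
Then $v$ solves \eqref{ss}. By \eqref{mod}, $(\lambda^2)_t=2\lambda_s/\lambda=-2\beta+O(\beta^2)$. Thus $\lambda$ decreases, and
\begin{equation}\label{frame}
\rho:=\frac\lambda{\tilde\lambda}=1+O(\beta),\qquad y_0:=\frac{x(t)-x(t_2)}{\tilde\lambda}=O\big(\beta^{-1}\overline\D^{1/2}+\beta^7\big).
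\end{equation}
Note that $\rho=1$ and $y_0=0$ at $s=s_2$. We write $\cS(s)$ and $\N(s)$ for $\cS(v)$ and $\N(v)$.

\begin{proposition}\label{P:eps}
Assume \eqref{I}, with $\beta$ small and $\alpha_0\le\frac1{200}$.
\begin{enumerate}
\item Almost monotonicity:
\begin{equation}\label{mono}
\cS(s_2)-\cS(s_1)+c\int_I\N\,ds\le C\Gamma|I| .
\end{equation}
If $\kappa'>1$, the right-hand side can be replaced by $-\Gamma|I|$.
\item Expansion: for $s\in I$,
\begin{equation}\label{expan}
|\cS-J_\mu(b)|\le C\big(\D^{1/2}\overline\D^{1/2}+\beta^8\big).
\end{equation}
\item Coercivity: if $\mu=1$ and $\alpha_0$ is small in terms of $\kappa,\eta$, then at $s=s_2$,
\begin{equation}\label{coer}
\cS-J_1(b)\ge c\|\e\|_b^2-C\beta^8 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Write $v=p+e$, where $p$ and $e$ are the images of $Q_b$ and $\e$ under $w\mapsto e^{i\gamma}\rho^{-2}w((\cdot-y_0)/\rho)$. By \eqref{mass} and \eqref{frame}, Proposition \ref{P:vir} applies. Since $d\tau=\rho^2ds$, we get \eqref{mono}.

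If $\kappa'>1$, then $\int\psi_*'\langle r\rangle^{-2}Q^2=\infty$. As $\beta\to0$, $|v|\to Q$ in $L^2_{\rm loc}$, uniformly on $I$. Hence $\N/\Gamma\to\infty$, and half of the term $c\,\N$ dominates $(C+1)\Gamma$.

(2) Expand $\F(p+e)$. In the terms containing $p$, we may replace $\psi$ and $\chi$ by $0$, at the cost of $O(e^{-c/\beta})$. Since $P(Q_b)=0$ and $(\e,i\Lambda Q_b)=0$, we get
\begin{equation}\label{Sexp}
\cS=J_\mu(b)+2\tilde\lambda^2E_0+2\mu(\e,Q_b)+\F(e)+O\big(\beta|y_0|\|\nabla\e\|+e^{-c/\beta}\big).
\end{equation}
Now use \eqref{energy}, \eqref{Fcoer} and \eqref{frame}.

(3) At $s=s_2$, \eqref{Sexp} and \eqref{energy} give
\[
\cS-J_1(b)=\|\nabla\e\|^2+\F(\e)-\mathcal Q(\e)+O\big((\beta+\|\e\|_{H^1})\|\nabla\e\|^2+\beta^8\big).
\]
By \eqref{mass}, \eqref{orth} and \eqref{mod}, it suffices to show that, for small $\beta$ and all $w\in H^1$,
\[
\|\nabla w\|^2+\F(w)-\mathcal Q(w)\ge c\|w\|_\beta^2-C\sum_{\phi\in\Z}(w,\phi)^2 .
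\]
If this fails, there are $\beta_n\to0$ and $w_n$ with $\|w_n\|_{\beta_n}=1$, such that $(w_n,\phi)\to0$ for $\phi\in\Z$ and the left-hand side has nonpositive upper limit. A subsequence converges weakly in $H^1_{\rm loc}$ to some $w\in H^1$ orthogonal to $\Z$.

Since $\int_{r\ge A}V_Q|w_n|^2\le C/A$, we have $\mathcal Q(w_n)\to\mathcal Q(w)$. The integrand of $\|\nabla w_n\|^2+\F(w_n)$ is nonnegative, and its coefficients converge locally to those of the squared $H^1$ norm. Hence $(\cL w,w)\le0$, and $w=0$ by Lemma \ref{L:coer}. Then $\mathcal Q(w_n)\to0$, which contradicts \eqref{Fcoer}.
\end{proof}

\subsection{A substitute for the spectral property}
The next statement is proved in Appendix \ref{A:Liou}.

\begin{proposition}[Liouville property]\label{P:Liou}
Fix $\kappa_0$ with $\max(\frac12,\sqrt{1-\omega_0})<\kappa_0<1$, and put
\[
\|w\|_*=\big\|\langle r\rangle^{-2}e^{\kappa_0r}(|w|+|\nabla w|)\big\| .
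\]
Let $\omega\in\R$, and let $w=g+if$ be orthogonal to $\Z$, with $\|w\|_*<\infty$ and
\begin{equation}\label{eig}
L_+g=\omega f,\qquad L_-f=\omega g .
\end{equation}
Then $w=0$.
\end{proposition}

\begin{proposition}\label{P:obs}
Let $w\in L^2(\R;H^1)$ have compact support in $(s,y)$, and suppose $F=w_s+i\cL w\in L^2(\R\times\R^4)$. Then, with $C$ independent of the support,
\[
\int\|w\|_*^2\,ds\le C\int\Big(\|e^{\kappa_0r}F\|^2+\sum_{\phi\in\Z}(w,\phi)^2\Big)ds .
\]
\end{proposition}

\begin{proof}
Take the Fourier transform in $s$ of $\Re w$ and $\Im w$. By Plancherel's theorem, it suffices to prove the following, uniformly in $\omega\in\R$. For real, compactly supported $g,f\in H^2$, with $F_1=L_+g-\omega f$ and $F_2=L_-f-\omega g$,
\begin{equation}\label{res}
\|g+if\|_*\le C\|e^{\kappa_0r}(F_1+iF_2)\|+C\sum_{\phi\in\Z}|(g+if,\phi)| .
\end{equation}

Let $\psi$ be smooth and odd, with $\psi'>0$ and $\psi=r^{-2}e^{2\kappa_0r}$ for large $r$. Let $X=\psi y/r$. For real, compactly supported $\varphi\in H^2$ and any $z\in\R$,
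\[
\big((L_--z)\varphi,\ 2X\cdot\nabla\varphi+(\operatorname{div}X)\varphi\big)=\mathcal B+\int\psi V_Q'\varphi^2,
\]
where $\mathcal B$ is given by \eqref{sq} with $v=\varphi$, $\beta=0$ and $\Theta=0$. For large $r$, we have $\cW\ge\psi'/(2r^2)$, while $\psi V_Q'=O(\psi'r^{-3})$. Using \eqref{grad}, multiplied by $c\langle r\rangle^{-2}$, we see that the right-hand side is at least $c\|\varphi\|_*^2-C\|\varphi\|^2$. Hence
\[
\|\varphi\|_*\le C\|e^{\kappa_0r}(L_--z)\varphi\|+C\|\varphi\| .
\]
Apply this to $\varphi=g\pm f$, for which $(L_-\mp\omega)\varphi=F_1\pm F_2+2QV[Qg]$. Since $\|e^{\kappa_0r}QV[Qg]\|\le C\|g\|$, we obtain
\[
\|g+if\|_*\le C\|e^{\kappa_0r}(F_1+iF_2)\|+C\|g+if\| .
\]

Suppose that \eqref{res} fails. Then there are $\omega_n$ and $w_n=g_n+if_n$ with $\|w_n\|=1$ and $\|w_n\|_*$ bounded, for which the right-hand side of \eqref{res} tends to $0$. A subsequence converges in $L^2$ to some $w\ne0$. The equations show that $\omega_nw_n$ is bounded in $H^{-1}$, so $\omega_n$ is bounded. Passing to the limit contradicts Proposition \ref{P:Liou}.
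\end{proof}

\section{Proof of Theorem \ref{MT}}\label{S:proof}

We fix a set of weights with $\mu=1$ and $\kappa_0<\kappa'<\kappa<1$. Then we fix $\alpha_0$ so small that Propositions \ref{P:dec} and \ref{P:eps} apply. The small constant $\beta_0$ is chosen last.

\subsection{Control of the error term}

\begin{proposition}\label{P:step}
Suppose that $\beta:=b(s_1)\in(0,\beta_0]$ and $\D(s_1)\le\beta^6$. Then there is $s'\ge s_1+1$ such that the solution and its decomposition exist on $[s_1,s']$,
\begin{equation}\label{trap}
\D\le C\beta^6,\qquad|b-\beta|\le C\beta^3\qquad\text{on }[s_1,s'],
\end{equation}
and $\D(s')\le b(s')^6$.
\end{proposition}

\begin{proof}
Let $S=\beta^6/\Gamma$. By \eqref{Gam}, $S\ge e^{c/\beta}$.

\step{Step 1: Stability up to time $s_1+S$.}
Let $s_2\le s_1+S$ be such that \eqref{I} holds on $[s_1,s_2]$. Combine \eqref{mono}, \eqref{expan} at $s_1$, and \eqref{coer} at $s_2$. This gives
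\[
J_1(b(s_2))-J_1(\beta)+c\|\e(s_2)\|_b^2\le C\beta^6+C\beta^3\overline\D^{1/2}.
\]
Since $\lambda$ decreases, $\lambda^2|E_0|\le\beta^6$. By \eqref{J},
\[
(b(s_2)-\beta)^2+\D(s_2)\le C\beta^6+C\beta^3\overline\D^{1/2}.
\]
The same inequality holds at all earlier times. Taking the supremum gives \eqref{trap} on $[s_1,s_2]$, which strictly improves \eqref{I}. By \eqref{mass}, the decomposition persists. On bounded intervals of $s$, the scale $\lambda$ is bounded below, so the solution persists too. Thus \eqref{trap} holds on $I=[s_1,s_1+S]$.

\step{Step 2: Decay in space.}
Denote by $[\,\cdot\,]_I$ the mean value over $I$. By \eqref{mono}, \eqref{expan} and \eqref{J}, we have $[\N]_I\le C\Gamma$. Fix $\kappa_1\in(\kappa_0,\kappa')$, and put
\[
R=|\log\beta|^2,\qquad\D_{\rm ext}=\int_{r\ge R}\Big(|\nabla\e|^2+\frac{|\e|^2}{1+br}\Big).
\]
For $r\ge R-1$, we have $\psi'\ge\Gamma e^{2\kappa_1R}$. By \eqref{frame} and the decay of $Q_b$,
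\begin{equation}\label{ext}
[\D_{\rm ext}]_I\le C\beta^{-2}e^{-2\kappa_1R}\le\beta^8e^{-2\kappa_0R}.
\end{equation}
Hardy's inequality gives $|\Im\int\bar\e\nabla\e|\le R\|\nabla\e\|^2+\D_{\rm ext}^{1/2}$. Therefore $[\Xi^2]_I\le C\beta^8$.

\step{Step 3: Damping.}
Let $\theta(r)$ equal $1$ for $r\le R$ and $0$ for $r\ge R+1$, with bounded derivatives. Let $\vartheta(s)$ be supported in $I$, equal to $1$ on its middle half, with $|\vartheta'|\le C/S$. Put $w=\vartheta\theta\e$. By \eqref{Hardy},
\[
|U-V_Q|\le C\beta,\qquad\big|U-V[|Q_b|^2]-2V[Q\,\theta\,\Re\e]\big|\le C\beta^4 .
\]
So \eqref{eqe} and \eqref{mod} show that $F=w_s+i\cL w$ satisfies, on $I$,
\begin{align*}
|F|\le{}&C\beta R\,(|w|+|\nabla w|)+C(|\e|+|\nabla\e|)\mathbf 1_{R\le r\le R+1}\\
&+C(\Xi+\beta^4)e^{-\kappa_1r}+CS^{-1}\theta|\e| .
\end{align*}
Consequently,
\[
\|e^{\kappa_0r}F\|\le C\beta R^3\|w\|_*+Ce^{\kappa_0R}\D_{\rm ext}^{1/2}+C(\Xi+\beta^4).
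\]
Also $|(w,\phi)|\le C\beta^4$ for $\phi\in\Z$, by \eqref{orth} and \eqref{mod}. Apply Proposition \ref{P:obs} and absorb the first term, using $\beta R^3\to0$. We obtain $[\|w\|_*^2]_I\le C\beta^8$.

Together with \eqref{ext}, this gives a time $s'$ in the middle half of $I$ at which $\|\e\|_b^2\le C\beta^8$. At that time, $\lambda^2|E_0|\le e^{-\beta S/4}$. Hence $\D(s')\le C\beta^8\le b(s')^6$.
\end{proof}

Let $\mathcal O$ be the set of data which, after the Galilean transform that cancels their momentum, satisfy \eqref{stand} and admit the decomposition \eqref{dec} at $t=0$ with
\[
0<b<\beta_0/2,\qquad\D<b^6 .
\]
This set is open. If $\|u_0-Q_b\|_{H^1}\le b^7$, then the momentum, the energy, $\|\e(0)\|_{H^1}$ and $b(0)-b$ are all $O(b^7)$. So $u_0\in\mathcal O$ when $b$ is small.

Fix $u_0\in\mathcal O$, with zero momentum. Iterating Proposition \ref{P:step} shows that, as long as $b\le\beta_0$,
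\begin{equation}\label{reg}
b>0,\qquad\D\le Cb^6,\qquad\Mod\le Cb^3 .
\end{equation}

\subsection{The law of the parameter $b$}
Consider an interval $I=[s_1,s_2]$ on which \eqref{reg} holds, with $b(s_1)=\beta$ and $|1/b-1/\beta|\le1$. We apply Proposition \ref{P:eps} with other weights. By \eqref{expan}, $\cS=J_\mu(b)+O(\beta^6)$ on $I$.

First take $\mu>\kappa^2$ and $\kappa'>1$. Then
\begin{equation}\label{low}
J_\mu(b(s_2))-J_\mu(\beta)+\Gamma|I|+c\int_I\N\,ds\le C\beta^6 .
\end{equation}
By \eqref{J}, $J_\mu'$ is positive and comparable to $\beta$. Hence
\begin{equation}\label{low2}
b(s_2)\le\beta+C\beta^5,\qquad\Gamma|I|+\int_I\N\,ds\le C\beta^3 .
\end{equation}
We require $\beta_0$ to be small enough for this to hold with $\kappa=2$, $\mu=5$ and a fixed $\eta$. Then $b$ leaves the range $|1/b-1/\beta|<1$ in finite time, and it can only do so through the value $1/b=1/\beta+1$.

It follows that \eqref{reg} holds for all $s\ge0$. Moreover, there are times $0=\sigma_0<\sigma_1<\cdots$ such that
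\[
\frac1{\beta_j}:=\frac1{b(\sigma_j)}=\frac1{b(0)}+j,\qquad\Big|\frac1b-\frac1{\beta_j}\Big|\le1\quad\text{on }I_j=[\sigma_j,\sigma_{j+1}].
\]

Now let $\kappa>1$ be arbitrary and $\eta$ small. For large $j$, \eqref{low2} and \eqref{Gam} give
\[
\beta_j\log|I_j|\le\pi\kappa^2+13\kappa\eta .
\]
Next take $\kappa^2<\mu<1$. Then $J_\mu'$ is negative and comparable to $-\beta$. For large $j$, \eqref{mono} gives
\[
c\beta_j^3\le J_\mu(\beta_{j+1})-J_\mu(\beta_j)\le C\beta_j^6+C\Gamma|I_j| .
\]
Hence $\liminf\beta_j\log|I_j|\ge\pi\kappa^2-13\kappa\eta$. Letting $\eta\to0$ and $\kappa\to1$ in both estimates, we find $\log|I_j|\sim\pi j$. So $\log\sigma_j\sim\pi j$, and
\begin{equation}\label{law}
b(s)\log s\to\pi\qquad\text{as }s\to\infty .
\end{equation}

\subsection{Finite time blow-up and the blow-up rate}
By \eqref{reg} and \eqref{law}, $-\lambda_s/\lambda\sim\pi/\log s$. Thus $-\log\lambda\sim\pi s/\log s$, and $T=\int_0^\infty\lambda^2ds$ is finite. Since
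\[
\frac d{ds}(\lambda^2\log s)=-(2\pi+o(1))\lambda^2,
\]
we have $\lambda^2\log s\sim2\pi(T-t)$. This implies $\log|\log(T-t)|\sim\log s$, and so
\[
\lambda^2\sim\frac{2\pi(T-t)}{\log|\log(T-t)|}.
\]
Finally, $\|\nabla(Q_b+\e-Q)\|\to0$, so $\lambda\|\nabla u\|\to\|\nabla Q\|$. This proves \eqref{rate}.

\subsection{The blow-up profile}
We have $|x_s|\le Cb^3\lambda\le-C\lambda_s$. So $x(t)$ converges, say to $0$, and $|x(t)|\le C\lambda(t)$. Apply \eqref{low2} with $\kappa=2$ on each $I_j$, keeping only the last term of $\N$. For a large constant $A$ and $\varrho(t)=A\lambda(t)/b(t)$, we get
\begin{equation}\label{outer}
\int_0^T\int_{|x|\ge\varrho(t)}|\nabla u|^2\,dx\,dt\le C\sum_j\beta_j^2<\infty .
\end{equation}
By \eqref{reg}, $\varrho$ decreases to $0$.

Let $\theta_a=\theta(\cdot/a)$, where $\theta=0$ for $|x|\le1$ and $\theta=1$ for $|x|\ge2$. On the support of $\theta_a$, \eqref{Hardy} gives
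\[
V[|u|^2]\le Ca^{-2}+\|\nabla(\theta_{a/4}u)\|^2,
\]
which is integrable in time by \eqref{outer}. Hence $(i\partial_t+\Delta)(\theta_au)\in L^1([0,T);L^2)$. By Duhamel's formula, $u(t)$ converges in $L^2(|x|\ge a)$ for every $a>0$. Call the limit $u^*\in L^2$. The left-hand side $\tilde u(t)$ of \eqref{prof} then converges weakly to $u^*$.

Hardy's inequality outside a ball gives
\[
\Big|\frac d{dt}\int\theta_a|u|^2\Big|\le C\int_{|x|\ge a}|\nabla u|^2 .
\]
Integrate this over $[t,T)$ with $a=\varrho(t)$. By \eqref{outer}, $\int\theta_{\varrho(t)}|u(t)|^2\to\|u^*\|^2$. On the other hand,
\[
\int_{|x|\le2\varrho(t)}|\tilde u(t)|^2\le C(b^2+\D)\to0,
\]
and the rescaled ground state has vanishing mass in $|x|\ge\varrho(t)$. Thus $\|\tilde u(t)\|\to\|u^*\|$, and the convergence is strong.

Both conclusions of Theorem \ref{MT} are preserved by Galilean transforms, after a change of $x(t)$, $\gamma(t)$ and $u^*$. The proof is complete.\qed

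\appendix

\section{Comparison of the ground state with a Gaussian}\label{A:Gauss}

Testing \eqref{GN} with $u=\pi^{-1}e^{-r^2/2}$ gives $\frac12\le4/M_Q$. Thus
\begin{equation}\label{eight}
M_Q\le8 .
\end{equation}

\begin{lemma}\label{L:contr}
Define $\sigma(r)$ by $m(r)=M_Q\int_0^{\sigma(r)}te^{-t}dt$. Then $0<r\sigma'/\sigma\le2$.
\end{lemma}

\begin{proof}
We first show that $\log Q$ is convex in $t=r^2$. Let $n=-Q'/(rQ)\ge0$, so that $(Q^2)_t=-nQ^2$. The equation of $Q$ reads $2tn_t+4n=tn^2-1+V_Q$. Differentiating it, we find
\[
H_t=\tfrac12t^2Q^2\big(n^2-m/t^2\big),\qquad H:=t^3Q^2n_t .
\]
The function $H$ vanishes at $0$ and at infinity. Since $Q$ decreases, so does $m/t^2$. Suppose $H>0$ on some maximal interval. There $n^2-m/t^2$ increases, so $H_t$ can only change sign from negative to positive. As $H$ vanishes at both ends, this is impossible. Thus $n_t\le0$.

Fix $t$, and put $z=tn$ and $D=t\,m_t=\pi^2t^2Q^2$. Convexity gives
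\[
m\ge D\int_0^1ae^{z(1-a)}da,\qquad M_Q-m\ge D\int_1^\infty ae^{z(1-a)}da .
\]
By the definition of $\sigma$, both become equalities if $z$ is replaced by $\sigma$ and $D$ by $M_Q\sigma^2e^{-\sigma}$. The first integral increases with $z$, and the second decreases. Using the first inequality if $z\ge\sigma$, and the second otherwise, we get $D\le M_Q\sigma^2e^{-\sigma}$. Since $D=M_Q\sigma e^{-\sigma}t\sigma_t$, this says $t\sigma_t\le\sigma$.
\end{proof}

\begin{lemma}\label{L:HS}
Let $\tau=\log r$, $q=2\pi r^2Q$ and $\nu\ge3$. The operator $\mathcal K=q(\nu^2-\partial_\tau^2)^{-1}q$ satisfies, for some $c_1<1$,
\[
\int(\mathcal Kg)^2d\tau\le c_1\int(M_Q-m)g^2d\tau .
\]
\end{lemma}

\begin{proof}
We have $q^2d\tau=2\,dm$, and the kernel of $(\nu^2-\partial_\tau^2)^{-1}$ is positive and at most $\frac16e^{-3|\tau-\tau'|}$. So the squared Hilbert--Schmidt norm of $\mathcal K(M_Q-m)^{-1/2}$ is at most
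\[
\frac19\iint e^{-6|\tau-\tau'|}\frac{dm(\tau)\,dm(\tau')}{M_Q-m(\tau')}\le\frac{M_Q}9\iint\frac{\sigma'}{1+\sigma'}\,d\Omega .
\]
Here we used Lemma \ref{L:contr}; $\sigma'$ now denotes a second variable, and
\[
d\Omega=\Big(\frac{\min(\sigma,\sigma')}{\max(\sigma,\sigma')}\Big)^3\sigma e^{-\sigma}\,d\sigma\,d\sigma' .
\]
For $-3<a<2$,
\[
\iint\sigma'^a\,d\Omega=\Big(\frac1{4+a}+\frac1{2-a}\Big)\int_0^\infty\sigma^{2+a}e^{-\sigma}d\sigma .
\]
For $a=0,-\frac12,-1$, this equals $\frac32$, $\frac{18\sqrt\pi}{35}$, $\frac23$ respectively. By the Cauchy--Schwarz inequality,
\[
\iint\frac{d\Omega}{1+\sigma'}\ge\frac{(18\sqrt\pi/35)^2}{\frac32+\frac23}=\frac{1944\,\pi}{15925}>\frac38 .
\]
By \eqref{eight}, the squared norm is less than $\frac89(\frac32-\frac38)=1$.
\end{proof}

\section{Proof of the Liouville property}\label{A:Liou}

Suppose that $w=g+if\ne0$ satisfies the assumptions of Proposition \ref{P:Liou}. By Lemma \ref{L:coer},
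\[
\omega_0\|w\|^2\le(\cL w,w)=2\omega(f,g)\le|\omega|\|w\|^2 .
\]
Changing the sign of $f$ if necessary, we may assume $\omega\ge\omega_0$. The system \eqref{eig} commutes with rotations. So we may also assume that $g$, $f$ and $W=V[Qg]$ are radial functions times one normalized real spherical harmonic of degree $\ell$. We keep the same letters for the radial factors.

\subsection{The sectors $\ell\ge2$}
Since $\Lambda$ is antisymmetric, \eqref{eig} gives
\[
(L_+g,\Lambda g)+(L_-f,\Lambda f)=0 .
\]
Put $\tilde g=rg$, $\tilde f=rf$, $\tau=\log r$ and $\nu=\ell+1\ge3$. Then $(\nu^2-\partial_\tau^2)(rW)=4\pi^2r^2Q\tilde g$ and $r\Lambda g=\tilde g_\tau+\tilde g$. Using $rV_Q'=-2m/r^2$, we find
\begin{align*}
(L_-f,\Lambda f)&=\int\big(\tilde f_\tau^2+(\nu^2-m)\tilde f^2\big)d\tau,\\
(L_+g,\Lambda g)&=\int\big((\tilde g_\tau+\tilde g)^2+(\nu^2-1-m)\tilde g^2-2(\tilde g_\tau+\tilde g)\mathcal K\tilde g\big)d\tau\\
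&\ge\int\big((8-m)\tilde g^2-(\mathcal K\tilde g)^2\big)d\tau .
\end{align*}
By \eqref{eight} and Lemma \ref{L:HS}, both forms are positive definite. Hence $f=g=0$, a contradiction.

\subsection{The sectors $\ell=0,1$}
The conditions $g\perp Q,y_jQ$ give
\begin{equation}\label{pole}
\int_0^\infty Qg\,r^{\ell+3}dr=0 .
\end{equation}
So Newton's formula reduces to an integral from infinity:
\begin{equation}\label{Wf}
W(r)=-\frac{2\pi^2}{\ell+1}\int_r^\infty\Big[\Big(\frac{r'}r\Big)^{\ell+2}-\Big(\frac r{r'}\Big)^{\ell}\Big]Q(r')g(r')\,r'dr' .
\end{equation}

\step{Step 1: Behavior at infinity.}
The functions $\varphi_\pm=r^{3/2}(g\pm f)$ satisfy
\[
-\varphi_\pm''+\big(1\mp\omega+O(r^{-2})\big)\varphi_\pm=2r^{3/2}QW .
\]
They and their derivatives are $O(e^{-ar})$ for every $a<\kappa_0$. By \eqref{Wf}, a bound $g=O(e^{-ar})$ implies that the right-hand side is $O(e^{-(a+1)r})$.

The solutions of the homogeneous equation for $\varphi_+$ grow at an exponential rate at most $\sqrt{(1-\omega)_+}<\kappa_0$. Their Wronskians with $\varphi_+$ therefore vanish at infinity. So $\varphi_+$ is given by variation of constants from $+\infty$, and $\varphi_+=O(e^{-(a+1)r})$.

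The homogeneous equation for $\varphi_-$ has solutions asymptotic to $e^{\pm\sqrt{1+\omega}\,r}$. Iterating the gain in $a$, we obtain a constant $A$ such that
\[
\varphi_-=(A+o(1))e^{-\sqrt{1+\omega}\,r},\qquad\varphi_+=o\big(e^{-\sqrt{1+\omega}\,r}\big).
\]
If $A=0$, then $(\varphi_+,\varphi_-)$ solves a homogeneous Volterra system from infinity with an exponentially small kernel. It then vanishes for large $r$, hence everywhere, by uniqueness for the differential system in $(g,f,W)$. So we may assume $A>0$. Then $g>0$ and $f<0$ for large $r$.

\step{Step 2: Propagation of the signs.}
Put $G=g/Q$ and $F=-f/Q$. The system \eqref{eig} becomes
\begin{align*}
(r^3Q^2G')'&=r^3Q^2\big(\ell(\ell+2)r^{-2}G+\omega F-2W\big),\\
(r^3Q^2F')'&=r^3Q^2\big(\ell(\ell+2)r^{-2}F+\omega G\big).
\end{align*}
Let $(r_0,\infty)$ be the largest interval on which $G>0$ and $F>0$. There $W<0$ by \eqref{Wf}, so both right-hand sides are positive. Since $r^3Q^2G'$ and $r^3Q^2F'$ tend to $0$ at infinity, $G$ and $F$ are decreasing on $(r_0,\infty)$. Hence neither can vanish at $r_0$, and $r_0=0$. Thus $g>0$ on $(0,\infty)$, which contradicts \eqref{pole}. This proves Proposition \ref{P:Liou}.\qed

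\end{document}
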